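\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\eq{\mathbf{e}_q}
\def\mand{\qquad\mbox{and}\qquad}

\begin{document}

\title[Prime Factors of Modular Inverses]
{Prime Factors of Modular Inverses and Products in Residue Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11N25, 11N36, 11N37, 11L05}
\keywords{Modular hyperbola, parity problem, Chowla conjecture, Fermat quotients}

\begin{abstract}
Let $q$ be a large prime, let $a$ be any integer coprime to $q$, and define
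$x^*\in[1,q-1]$ by $xx^*\equiv a\pmod q$. We show that, as $p$ runs through the
primes below $q$, the Liouville function $\lambda(p^*)$ has mean $o(1)$ and $p^*$
obeys Dickman's law. For each fixed $k\ge 800$ we represent $a$ as the product of
a prime $p<q$ and an integer $n<q$ with exactly $k$ prime factors. We also prove
the Chowla-type estimate $\sum_{x<q}\lambda(x)\lambda(x^*)=o(q)$. These problems
lie at the square-root barrier, which our estimates pass by an arbitrary power of
$\log q$. The proofs use characters built from Fermat quotients and the recently
established zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a large prime and let $a$ be an integer with $\gcd(a,q)=1$. For $x$
coprime to $q$ we define $x^*$ by
$$
xx^*\equiv a\pmod q,\qquad 1\le x^*<q.
$$
We write $\Omega(n)$ for the number of prime factors of $n$, counted with
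multiplicity, and $\lambda(n)=(-1)^{\Omega(n)}$. An integer with no prime factor
above $y$ is called $y$-smooth.

Harman and Shparlinski~\cite{HS} have shown that $a$ is congruent to a product of
$14$ positive integers up to $q^{1/(4\sqrt e)+\varepsilon}$, and have pointed out
two limitations of the available methods. The first is the Burgess exponent. It
has now been removed by the zero-free half-plane of~\cite{QRH}. The second is that
$k$ variables of size $q^\vartheta$ can be treated only when $k\vartheta>2$.
Unless there are long unweighted variables, to which Kloosterman sums apply, this
square-root barrier remains even under the Generalised Riemann Hypothesis (GRH).

The best known problem at the barrier is the conjecture of Erd\H os, Odlyzko and
S\'ark\"ozy~\cite{EOS} that $p^*$ is prime for some prime $p<q$.
Shparlinski~\cite{Shp} has shown that $\Omega(p^*)\le 17$ for some $p<q$, by a
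sieve argument which cannot prescribe the parity of $\Omega(p^*)$. In the results
which do control the parity, the product is allowed to exceed $q^2$. Thus
Matom\"aki and Ter\"av\"ainen represent $a$ by three primes up to $q$
in~\cite{MT1}, and find both signs of $\lambda$ in the class of $a$ below
$q^{2+\varepsilon}$ in~\cite{MT2}. By a result of Banks and
Shparlinski~\cite{BS}, combined with~\cite{QRH}, one of the three primes can be
taken to be $O((\log q)^{16})$. The difficulty is already visible in the identity
$$
\sum_{x<q}\lambda(x)\lambda(x^*)=\frac1{q-1}\sum_{\chi\bmod q}\overline\chi(a)
\Bigl(\sum_{x<q}\lambda(x)\chi(x)\Bigr)^2 .
$$
Taking absolute values on the right gives exactly the trivial bound $q-1$,
whatever is known about the individual character sums.

Here we determine the statistics of the prime factors of $p^*$, including their
parity, for every large prime $q$ and every $a$. We call an arithmetic function
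$g$ with $|g|\le1$ {\it stable\/} if there is $\zeta$ with $|\zeta|=1$ such that
$$
g(pn)=\zeta g(n)\quad\text{for all primes } p\le\exp\bigl((\log q)^{1/1000}\bigr)
\text{ and all $n$ with } p\nmid n .
$$
Examples are $\lambda$, the M\"obius function, the indicator function of the
$q^{1/\sigma}$-smooth integers for a fixed $\sigma\ge 1$, and products of these.
All our estimates are uniform in $a$.

\begin{theorem}\label{thm:primes}
For any fixed $A>0$ there is $\delta>0$ such that for $q(\log q)^{-A}\le X<q$ and
any stable function $g$ we have
$$
\sum_{p\le X}g(p^*)=\frac{\pi(X)}{q}\sum_{n<q}g(n)
+O\left(\frac{\pi(X)}{(\log q)^{\delta}}\right).
$$
\end{theorem}

Let $\rho$ be the Dickman function. The classical mean values of $\lambda$ and of
the smooth integers now give the following.

\begin{cor}\label{cor:primes}
For fixed $A>0$ and $\sigma\ge1$, and $q(\log q)^{-A}\le X<q$, we have
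$\sum_{p\le X}\lambda(p^*)=o(\pi(X))$, and $p^*$ is $q^{1/\sigma}$-smooth for
$(\rho(\sigma)+o(1))\pi(X)$ primes $p\le X$.
\end{cor}

Note that for the smallest admissible $X$ the products $pp^*$ are less than
$q^2(\log q)^{-A}$. We can also prescribe $\Omega(p^*)$ exactly. The next bound
has the expected order of magnitude, and the conjecture of~\cite{EOS} corresponds
to $k=1$.

\begin{theorem}\label{thm:exact}
For any fixed $k\ge800$ and a sufficiently large prime $q$, the number of solutions
to
$$
pn\equiv a\pmod q,\qquad p<q \text{ prime},\quad 1\le n<q,\quad \Omega(n)=k,
$$
is $\gg q(\log\log q)^{k-1}(\log q)^{-2}$.
\end{theorem}

The same method shows that the factorisations of $x$ and $x^*$ are uncorrelated.

\begin{theorem}\label{thm:mult}
For any fixed $A>0$ there is $\delta>0$ such that for $q(\log q)^{-A}\le X<q$, any
multiplicative function $f$ with $|f|\le1$ and any stable function $g$ we have
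$$
\sum_{x\le X}f(x)g(x^*)=\frac1q\sum_{x\le X}f(x)\sum_{n<q}g(n)
+O\left(\frac{X}{(\log q)^{\delta}}\right).
$$
\end{theorem}

This contains the analogue of the two-point Chowla conjecture for modular
hyperbolas.

\begin{cor}\label{cor:chowla}
There is an absolute constant $\delta>0$ such that
$$
\sum_{x<q}\lambda(x)\lambda(x^*)\ll q(\log q)^{-\delta}.
$$
Also, for fixed $\sigma,\tau\ge1$ there are $(\rho(\sigma)\rho(\tau)+o(1))q$
integers $x<q$ such that $x$ is $q^{1/\sigma}$-smooth and $x^*$ is
$q^{1/\tau}$-smooth.
\end{cor}

To our knowledge these results are new even under the GRH. We use the zero-free
half-plane from the preprint~\cite{QRH}, stated as Lemma~\ref{lem:QRH} below. The
other results we quote are standard. Some restriction on $g$ is necessary: in
Section~\ref{sec:add} we show that Theorem~\ref{thm:mult} fails for a character
defined by Fermat quotients. There we also return to the problem of~\cite{HS}.

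The closest earlier results concern the pairs $(n,n+1)$ and $(p,p-1)$, see
Tao~\cite{Tao}, Helfgott and Radziwi{\l}{\l}~\cite{HR}, OpenAI~\cite{Chowla,PD,Even}
and L\"u, Wang and Wu~\cite{LWW}. From this work, and especially from~\cite{PD}, we
take the idea of multiplying an equation by many small primes, reading it as a
graph on lattice vectors, and estimating a high trace. Our graph is a Kikuchi graph
in the sense of Wein, El Alaoui and Moore~\cite{WAM}, see also~\cite{GKM}.

The new point is the source of cancellation. A congruence to a single large modulus
leads to a graph whose edges carry Kloosterman phases. We observe that each phase
is a rational multiple $c$ of the difference of two numbers attached to the ends of
the edge, and we show that these numbers behave like independent random variables.
The terms in which $c$ has large height are then controlled by a short count of
closed walks. The other terms are sums of characters modulo $q^2$ defined by Fermat
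quotients.

\section{Preparations}

\subsection{Notation}\label{sec:not}

The constants implied by $O$, $\ll$ and $\gg$ may depend on the fixed parameters
$A$, $C$, $J$ and $k$, and $q$ is large in terms of these. We put
$$
\cL=\log q,\qquad U_0=\exp(\cL^{1/2}),\qquad U_1=q^{1/2}\exp(-\cL^{9/10}),
$$
and write $F_1\lll F_2$ if $F_1\ll F_2\cL^{-C}$ for every fixed $C$. The letters
$p$, $u$ and $\varpi$ denote primes. We put $\eq(z)=\exp(2\pi iz/q)$. In
congruences and inside $\eq$, fractions with denominators coprime to $q$ are
interpreted by modular inversion. We write $\overline z$ for the inverse of $z$ in
$\F_q$, with $\overline 0=0$.

Fix an integer $J\ge10$. Suppose that
\begin{equation}\label{eq:P}
\exp\bigl((\log\cL)^2\bigr)\le P_1,\qquad 2P_j\le P_{j+1}\quad(j<J),\qquad
P_J\le\exp(\cL^{1/1000}).
\end{equation}
Let $\cP_j$ be the set of primes in $(P_j,2P_j]$ and let $Y=P_1\cdots P_J$. Let
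$\cS$ be the set of the products $p_1\cdots p_J$, $p_j\in\cP_j$, which lie in some
given interval. Thus $\cS\subseteq(Y,2^JY]$ and $\#\cS\le Y$. For complex
$\gamma_m$ with $|\gamma_m|\le1$ we call
\begin{equation}\label{eq:G}
G(x)=\sum_{m\le q/Y}\ \sum_{s\in\cS}\gamma_m
\left(\mathbf 1_{xms\equiv a\,(\mathrm{mod}\,q)}-\frac1{q-1}\right),
\qquad x\in\F_q^*,
\end{equation}
a {\it basic function\/}. Our main task is to estimate bilinear sums of $G(uv)$.

Finally, let $H=\lfloor Y/2\rfloor$ and
$$
w(h)=\max\{0,1-|h|/H\},\qquad \kappa(m)=\sum_{h\in\Z}w(h)\eq(hm).
$$
The Fej\'er kernel $\kappa$ is nonnegative, $\kappa(0)=H$,
$\sum_{m\in\F_q}\kappa(m)=q$, and $\kappa(m)\gg Y$ for $1\le m\le q/Y$. So by the
Cauchy inequality, for any function $\Phi$ on $\F_q^*$,
\begin{equation}\label{eq:Cauchy}
\Bigl|\sum_{m\le q/Y}\gamma_m\Phi(a\overline m)\Bigr|^2
\ll\frac q{Y^2}\sum_{b\in\F_q^*}\kappa(a\overline b)|\Phi(b)|^2 .
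\end{equation}

\subsection{Some basic results}

Let $\cA_0$ be the multiset of the products $p_1p_2$ with $N<p_1\le2N$ and
$p_2\le q/N$, where $N$ runs through the numbers $2^iU_1\le q^{1/2}$, $i\ge0$. It
contains every $p_1p_2<q$ with $U_1<p_1\le p_2$. There are $O(\cL^{9/10})$ values
of $N$, so
\begin{equation}\label{eq:A0}
\#\cA_0\ll q\cL^{-11/10}.
\end{equation}

\begin{lemma}\label{lem:upper}
Let $\cA$ be $\cA_0$, or the set of positive integers up to $X<q$, or the set of
primes up to $X<q$. Let $b\in\F_q^*$, $1\le M<q$, and let $\cQ$ be a set of primes
not exceeding $q^{1/100}$. The number of $x\in\cA$ such that $xm\equiv b\pmod q$
for some positive $m\le M$ with no prime factor in $\cQ$ is
$$
\ll\frac{M\#\cA}{q}\prod_{p\in\cQ}\left(1-\frac1p\right)+q^{0.97}.
$$
\end{lemma}

\begin{proof}
In each case, for $h\in\F_q^*$ we have
\begin{equation}\label{eq:inv}
\sum_{x\in\cA}\eq(h\overline x)\ll q^{15/16+o(1)} .
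\end{equation}
For the integers this follows from the Weil bound. For the primes it follows from
the bound $(X^{15/16}+X^{2/3}q^{1/4})q^{o(1)}$ of Garaev~\cite{Gar}. For $\cA_0$,
let $E(N)$ be the number of solutions to
$\overline n_1+\overline n_2=\overline n_3+\overline n_4$ in $\F_q$ with
$1\le n_i\le N$. By the H\"older inequality, a sum of
$\eq(h\overline{n_1n_2})$ over $n_i$ in subsets of $[1,N_i]$ has eighth power at
most $q(N_1N_2)^4E(N_1)E(N_2)$ in absolute value, see~\cite{BG}.
Heath-Brown~\cite{HB} has shown that $E(N)\le(N^2+N^{7/2}q^{-1/2})q^{o(1)}$ for
$N<q$, see also~\cite{BG}. Taking $N_i=q^{1/2+o(1)}$ we get~\eqref{eq:inv}.

By~\eqref{eq:inv} and completion, the number of $x\in\cA$ with
$xm\equiv b\pmod q$ for some positive multiple $m\le M$ of $d$ is
$M\#\cA/(dq)+O(q^{0.95})$. An upper bound sieve of level $q^{1/100}$
(see~\cite[Chapter~6]{IK}) gives the result.
\end{proof}

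The next lemma is the moment estimate in the method of shifts by products, which
has been applied to Kloosterman sums by Friedlander and Iwaniec~\cite{FI}.

\begin{lemma}\label{lem:Holder}
Let $X_2=\lfloor\exp(\cL^{9/10})\rfloor$ and $n=\lceil2\cL^{1/10}\rceil$. For any
function $\nu\ge0$ on $\F_q^2$ we have
$$
\sum_{\xi,\tau\in\F_q}\nu(\xi,\tau)
\Bigl|\sum_{x=1}^{X_2}\eq\bigl(\xi\,\overline{(\tau+x)}\bigr)\Bigr|
\ll X_2\Bigl(\sum\nu\Bigr)^{1-1/n}\Bigl(q\sum\nu^2\Bigr)^{1/(2n)} .
$$
\end{lemma}

\begin{proof}
The $2n$-th moment of the inner sum over $(\xi,\tau)$ is $q$ times the number of
solutions $(\tau,x_1,\ldots,x_{2n})$ to
$$
\sum_{i\le n}\overline{(\tau+x_i)}=\sum_{i>n}\overline{(\tau+x_i)} .
$$
Unless $x_{n+1},\ldots,x_{2n}$ is a permutation of $x_1,\ldots,x_n$, the element
$\tau$ is one of the $-x_i$ or a zero of a nonzero rational function of degree at
most $2n$. So the moment is at most $q(q\,n!X_2^n+4nX_2^{2n})\le5nqX_2^{2n}$. It
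remains to apply the H\"older inequality.
\end{proof}

\subsection{Character sums}

We quote the main result of~\cite{QRH}.

\begin{lemma}\label{lem:QRH}
No Dirichlet $L$-function vanishes in the half-plane $\operatorname{Re}s>7/8$.
\end{lemma}

It is needed only for the following bound.

\begin{lemma}\label{lem:char}
Let $\cS'$ be the intersection of $\cS$ with an interval and with a residue class
modulo $\ell_0\le\cL^{J}$. For every nonprincipal character $\chi$ modulo $q^2$ we
have $\sum_{s\in\cS'}\chi(s)\lll Y$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:QRH} and the explicit formula~\cite[Theorem~12.10]{MV}, every
nonprincipal character $\psi$ modulo $d$ satisfies
$\sum_{p\le x}\psi(p)\ll x^{7/8}\log^2(dx)$. We detect the residue class by
characters modulo $\ell_0$, whose products with $\chi$ are nonprincipal. For fixed
$p_2,\ldots,p_J$ the prime $p_1$ runs through an interval. Hence the sum is
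$O(YP_1^{-1/8}\cL^2)$, and we recall~\eqref{eq:P}.
\end{proof}

In particular, for a function $\Phi$ on $\F_q^*$ with mean zero, the Parseval
identity gives
\begin{equation}\label{eq:var}
\sum_{b\in\F_q^*}\Bigl|\sum_{s\in\cS}\Phi(b\overline s)\Bigr|^2
\lll Y^2\sum_{b\in\F_q^*}|\Phi(b)|^2 .
\end{equation}

The Fermat quotient $(n^{q-1}-1)/q$ is additive modulo $q$, so for $b\in\F_q$
$$
\chi_b(n)=\eq\left(-b\,\frac{n^{q-1}-1}{q}\right),\qquad\gcd(n,q)=1,
$$
is a character modulo $q^2$. By the binomial theorem,
\begin{equation}\label{eq:Fermat}
\chi_b(n+\ell q)=\chi_b(n)\,\eq(b\ell\overline n).
\end{equation}

\subsection{Relations between fractions}

In this subsection and the next we assume that
\begin{equation}\label{eq:UV}
U_0\le U\le U_1\mand q\cL^{-2J}\ll UV\le q .
\end{equation}
Let $R=\exp(2\cL^{1/4})$. We call $t\in\F_q$ {\it exceptional\/} if for some $n$
with $2\le n\le\cL^{1/10}$ there are integer pairs
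$$
(y_i,v_i)\in[1,RU]\times[1,RV],\qquad v_i\equiv ty_i\pmod q,\qquad i=1,\ldots,n,
$$
with distinct ratios $v_i/y_i$, and nonzero integers $d_i$ with $|d_i|\le R$, such
that
\begin{equation}\label{eq:rel}
\sum_{i=1}^n d_i=0\mand\sum_{i=1}^n d_i\frac{v_i}{y_i}\equiv0\pmod{q^2}.
\end{equation}

\begin{lemma}\label{lem:exc}
There are at most $q\exp(-\cL^{1/2}/2)$ exceptional $t$.
\end{lemma}

\begin{proof}
For $i\ne j$ the numbers $\Delta_{ij}=(y_iv_j-y_jv_i)/q$ are nonzero integers with
$|\Delta_{ij}|\le R^2<q$. We fix $n$ and all $d_i$, $\Delta_{1i}$, $\Delta_{2i}$,
which can be done in $R^{O(\cL^{1/10})}$ ways. Subtracting $v_1/y_1$ from each
fraction in~\eqref{eq:rel} gives
$\sum_{i\ge2}d_i\Delta_{1i}/y_i\equiv0\pmod q$. Since
$\Delta_{12}y_i=\Delta_{1i}y_2-\Delta_{2i}y_1$, the ratio $z=y_2/y_1$ satisfies
$$
\sum_{i=2}^n\frac{d_i}{z-\Delta_{2i}/\Delta_{1i}}\equiv0\pmod q .
$$
The poles are distinct modulo $q$, because
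$\Delta_{1i}\Delta_{2j}-\Delta_{1j}\Delta_{2i}=\Delta_{12}\Delta_{ij}$. So there
are at most $n$ possibilities for $z$ modulo $q$. As $(RU)^2<q$, each of them
determines $y_2/y_1$ as a rational number. Moreover, $\gcd(y_1,y_2)$ divides
$\Delta_{12}$. Hence $y_1$ takes $R^{O(\cL^{1/10})}$ values in all.

Finally, $t$ is determined by $y_1$ and $v_1\le RV\le Rq/U_0$. So the number of
exceptional $t$ is at most $qU_0^{-1}\exp(O(\cL^{0.35}))$.
\end{proof}

\subsection{Using Kikuchi matrices}\label{sec:Kik}

We put
$$
K=\lfloor\cL^{1/20}\rfloor,\qquad Z=(2^JY)^K,\qquad r=\lceil\log Z\rceil,
$$
so that
\begin{equation}\label{eq:r}
r\ll\cL^{0.051},\qquad r\le K^J,\qquad Z^r=\exp\bigl(O(\cL^{0.102})\bigr).
\end{equation}
Let $\cB$ be the set of squarefree integers composed of exactly $K$ primes from
each $\cP_j$, and let $\cD$ be defined likewise with $K-1$ in place of $K$. Then
$\cB\subseteq[1,Z]$ and
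\begin{equation}\label{eq:BD}
\frac{\#\cB}{\#\cD}=\prod_{j=1}^J\frac{\#\cP_j-K+1}{K}\le\frac Y{K^J}.
\end{equation}

For $t\in\Z$ let $\cB_t$ be the set of $B\in\cB$ for which there are a prime $u$
and an integer $v$ with
$$
U<u\le1.1U,\quad 0.9V<v\le1.1V,\quad\gcd(v,Bu)=1,\quad v\equiv tBu\pmod q .
$$
Two such pairs $(u,v)$, $(u',v')$ satisfy $uv'\equiv u'v\pmod q$ and
$|uv'-u'v|<q$, so they coincide. We denote the unique pair by $(u_B,v_B)$ and put
$$
y_B=Bu_B\mand\theta_B=\frac1q\left(\frac{v_B}{y_B}-t\right).
$$
The denominator of $\theta_B$ is coprime to $q$. The fractions $v_B/y_B$ are reduced
and have distinct denominators, so they are distinct.

We call $B,B'\in\cB_t$ {\it adjacent\/} if $D=\gcd(B,B')$ belongs to $\cD$ and
both $B/D$ and $B'/D$ belong to $\cS$. In this case the {\it label\/}
$$
\ell(B,B')=\frac{y_Bv_{B'}-y_{B'}v_B}{Dq}
$$
is a nonzero integer of absolute value at most $2^{J+1}Y$.

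Let $\cC$ be the set of fractions $h_0/\ell_0$ with $|h_0|\le K^J$ and
$1\le\ell_0\le K^J$. Note that $0\in\cC$. For a rational $c$ we put
$\omega_c(B,B')=w(c\,\ell(B,B'))$ if $B$ and $B'$ are adjacent, $c\notin\cC$ and
$c\,\ell(B,B')\in\Z$. Otherwise we put $\omega_c(B,B')=0$. For $\xi\in\F_q$ let
$M_t(\xi)$ be the matrix indexed by $\cB_t$ with entries
$$
M_t(\xi)_{B,B'}=\sum_c\omega_c(B,B')\,\eq\bigl(\xi c(\theta_{B'}-\theta_B)\bigr).
$$
It is Hermitian, since $\omega_c(B,B')=\omega_c(B',B)$.

\begin{lemma}\label{lem:deg}
Uniformly in $t$ and in the variables which are not summed,
$$
\sum_{B'}\omega_c(B,B')\ll Y,\qquad\sum_c\omega_c(B,B')\ll Y,\qquad
\sum_{B'}\sum_c\omega_c(B,B')\ll K^JY^2 .
$$
\end{lemma}

\begin{proof}
We claim that $B$ has at most $K^J$ neighbours $B'$ with a given label $\ell$.
There are at most $K^J$ choices for $s=B/D$. With $s'=B'/D$ we have
$$
su_Bv_{B'}-s'u_{B'}v_B=\ell q .
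$$
As $\gcd(su_B,v_B)=1$, this determines $v_{B'}$ modulo $v_B$. Since $v_{B'}$ lies
in an interval of length $0.2V<v_B$, it is itself determined. Then so are
$s'u_{B'}$, $s'$ and $B'$, which proves the claim.

The second bound holds because $|c\ell|<H$, and the third follows from it and the
claim. For the first, write $c=h_0/\ell_0\notin\cC$ in lowest terms. Then
$(c\ell,\ell)$ is a nonzero integer multiple of $(h_0,\ell_0)$ with coordinates
$O(Y)$. This leaves $O(Y/K^J)$ possible labels.
\end{proof}

Let $X_1=\exp(\cL^{1/4})$ and let $\Pi$ be the set of primes in $(X_1,2X_1]$. We
write $\E_j$ for the average over $j=\varpi x$, where $(\varpi,x)$ runs through
$\Pi\times\{1,\ldots,X_2\}$ and $X_2$ is as in Lemma~\ref{lem:Holder}. By
$\|\cdot\|$ we denote the operator norm. The next lemma is the heart of the paper.

\begin{lemma}\label{lem:norm}
We have
$$
\sum_{t=0}^{q-1}\E_j\bigl\|M_t\bigl(a\,\overline{(t+j)}\bigr)\bigr\|
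\ll qY(rK^J)^{1/2}.
$$
\end{lemma}

\begin{proof}
By a {\it walk\/} we mean a sequence $B_0,c_1,B_1,\ldots,c_{2r},B_{2r}$ with
$B_{2r}=B_0$. We attach to it the rational numbers
$$
d_B=\sum_{\substack{1\le i\le 2r\\B_i=B}}c_i
-\sum_{\substack{1\le i\le 2r\\B_{i-1}=B}}c_i ,
$$
whose sum over $B$ is zero. Summing over the walks in $\cB_t$, we have
\begin{equation}\label{eq:trace}
\|M_t(\xi)\|^{2r}\le\operatorname{Tr}M_t(\xi)^{2r}
=\sum_{\text{walks}}\eq\Bigl(\xi\sum_Bd_B\theta_B\Bigr)
\prod_{i=1}^{2r}\omega_{c_i}(B_{i-1},B_i).
\end{equation}
A walk is {\it balanced\/} if all $d_B$ vanish.

\smallskip\noindent{\it Balanced walks.}
Call step $i$ {\it fresh\/} if $B_i\notin\{B_0,\ldots,B_{i-1}\}$, and
{\it final\/} if $B_{i-1}\notin\{B_i,\ldots,B_{2r}\}$. Each vertex of the walk
other than $B_0$ gives one fresh step and one final step. So the steps which are
fresh but not final are as many as those which are final but not fresh. At a final
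step the equation $d_{B_{i-1}}=0$ determines $c_i$ from the earlier part of the
walk. At a step which is not fresh, there are at most $2r$ choices for $B_i$.

We fix $t$, the vertex $B_0$, and the sets of fresh and of final steps. We then sum
over $(c_i,B_i)$ for $i=2r,\ldots,1$ in turn. By Lemma~\ref{lem:deg}, uniformly in
the earlier part of the walk, step $i$ contributes
$$
\begin{array}{c|cc}
&\text{final}&\text{not final}\\ \hline
\text{fresh}&O(Y)&O(K^JY^2)\\
\text{not fresh}&O(r)&O(rY)
\end{array}
$$
We pair the off-diagonal entries and recall that $r\le K^J$. There are at most
$Z\,4^{2r}$ choices of $B_0$ and of the two sets. So for each $t$ and $\xi$ the
balanced walks contribute to~\eqref{eq:trace} at most
\begin{equation}\label{eq:bal}
Z\bigl(C_0Y(rK^J)^{1/2}\bigr)^{2r},
\end{equation}
where $C_0\ge 1$ depends only on $J$.

\smallskip\noindent{\it Unbalanced walks.}
In a walk of nonzero weight each $c_i$ is a ratio of integers of size $O(Y)$.
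Hence at most $Z^{4r}$ walks occur, for all $t$ together. We fix an unbalanced
one. Its numbers $d_B$ do not depend on $t$. After multiplication by a common
denominator coprime to $q$, they become integers of absolute value at most
$Z^{3r}\le R/2$.

Let $\cT$ be the set of nonexceptional $t\in[0,q-1]$ for which the walk lies in
$\cB_t$, and for $t\in\cT$ put
$$
\Theta(t)=\sum_Bd_B\theta_B=\frac1q\sum_Bd_B\frac{v_B}{y_B}.
$$
The weight of the walk lies in $[0,1]$ and does not depend on $\xi$. So we have to
estimate
\begin{align*}
W&=\sum_{t\in\cT}\Bigl|\E_j\,\eq\bigl(a\Theta(t)\overline{(t+j)}\bigr)\Bigr|\\
&\le\frac1{X_2\#\Pi}\sum_{\xi,\tau\in\F_q}\nu(\xi,\tau)
\Bigl|\sum_{x=1}^{X_2}\eq\bigl(\xi\,\overline{(\tau+x)}\bigr)\Bigr|,
\end{align*}
where $\nu(\xi,\tau)$ counts the pairs $(t,\varpi)\in\cT\times\Pi$ with
$a\Theta(t)/\varpi\equiv\xi$ and $t/\varpi\equiv\tau\pmod q$. Clearly
$\sum\nu\le q\#\Pi$. We claim that
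\begin{equation}\label{eq:nu}
\sum\nu^2\ll Zq\#\Pi .
\end{equation}

Suppose that $(t,\varpi)$ and $(t',\varpi')$ give the same $(\xi,\tau)$. Then
$\varpi t'\equiv\varpi't\pmod q$ determines $t'$, so the case $\varpi=\varpi'$
contributes at most $q\#\Pi$. Let $\varpi\ne\varpi'$, and let $(y'_B,v'_B)$ be the
pairs attached to $t'$. Then $\varpi v'_B\equiv t\varpi'y'_B\pmod q$ and
$$
\sum_Bd_B\frac{v_B}{y_B}-\sum_Bd_B\frac{\varpi v'_B}{\varpi'y'_B}
\equiv0\pmod{q^2}.
$$
This relation has at most $4r\le\cL^{1/10}$ terms, and all the pairs $(y_B,v_B)$
and $(\varpi'y'_B,\varpi v'_B)$ lie in $[1,RU]\times[1,RV]$. Since $t$ is not
exceptional, all coefficients vanish once equal fractions are collected. Within
each of the two sums the fractions are distinct, and some $d_B$ is nonzero.
Therefore $v_B\varpi'y'_{B'}=\varpi v'_{B'}y_B$ for some $B$ and $B'$. As
$2P_J<\varpi<U$, we have $\varpi\nmid\varpi'y'_{B'}$, and so $\varpi\mid v_B$. Now
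$t$ is determined by $(B,u_B,v_B)$, so for given $\varpi$ and $\varpi'$ there are
$O(ZUV/\varpi)=O(Zq/X_1)$ possible $t$. Since $\#\Pi\le X_1$, we
obtain~\eqref{eq:nu}.

Lemma~\ref{lem:Holder} now yields
$$
W\ll q(Z/\#\Pi)^{1/(2n)}\ll q\exp(-\cL^{0.15}/5).
$$
By Lemma~\ref{lem:exc} the exceptional $t$ contribute less than this. In view
of~\eqref{eq:r}, all unbalanced walks together contribute $O(q)$ to the sum
of~\eqref{eq:trace} over $t$, averaged over $\xi=a\overline{(t+j)}$.

Together with~\eqref{eq:bal}, this gives
$$
\sum_{t=0}^{q-1}\E_j\bigl\|M_t\bigl(a\,\overline{(t+j)}\bigr)\bigr\|^{2r}
\ll qZ\bigl(C_0Y(rK^J)^{1/2}\bigr)^{2r}.
$$
As $Z^{1/(2r)}\ll1$, the H\"older inequality completes the proof.
\end{proof}

\subsection{Products in arithmetic progressions}

We can now prove our main estimate. In it the product $uvms$ of all the variables
is $O(q^2)$, and three of the four variables carry arbitrary coefficients.

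\begin{lemma}\label{lem:II}
Let $G$ be a basic function and let $U_0\le U\le U_1$. For any complex $\alpha_u$
and $\beta_v$ of absolute value at most $1$ we have
$$
\sum_{\substack{U<u\le1.1U\\u\text{ prime}}}\ \sum_{v\le q/U}\alpha_u\beta_vG(uv)
\ll q\cL^{-J/100}.
$$
\end{lemma}

\begin{proof}
An integer $n\ll q^2$ has $O(\cL^J)$ divisors in $\cS$, so $G\ll\cL^J$, and the
terms with $v\le q/(U\cL^{2J})$ contribute $O(q\cL^{-J})$. We split the other terms
into $O(\log\cL)$ sums $T$, in each of which $\beta_v$ is supported on an interval
$(V,1.1V]$ satisfying~\eqref{eq:UV}. By~\eqref{eq:r}, and since $J\ge10$, it is
enough to show that
\begin{equation}\label{eq:goal}
T\ll q(r/K^J)^{1/4}.
\end{equation}

Let $f(x)=\sum_{uv=x}\alpha_u\beta_v$. This function is $O(\cL)$ and is supported
on integers $x\le2q$ coprime to $q$. Put
$$
F(b)=\sum_{s\in\cS}\ \sum_{xs\equiv b\,(\mathrm{mod}\,q)}f(x),
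$$
and let $\mu\ll Y$ be the mean of $F$ on $\F_q^*$. Then
$T=\sum_m\gamma_m(F(a\overline m)-\mu)$. By~\eqref{eq:Cauchy},
\begin{equation}\label{eq:T}
|T|^2\ll\frac q{Y^2}\left(S_0+|S_1|+Y|S_2|+Y^3\right),
\end{equation}
where, with $b$ running through $\F_q^*$,
\begin{gather*}
S_0=\sum_b|F(b)-\mu|^2,\qquad S_1=\sum_b(\kappa(a\overline b)-1)|F(b)|^2,\\
S_2=\sum_b(\kappa(a\overline b)-1)F(b).
\end{gather*}
Here we have used that $\sum_b(\kappa(a\overline b)-1)=1-H$.

By~\eqref{eq:var} we have $S_0\lll qY^2$. For $h\in\F_q^*$ the Cauchy inequality
and the Weil bound give
$$
\Bigl|\sum_{u,v}\alpha_u\beta_v\eq(h\overline{uv})\Bigr|^2
\ll V\bigl(UV+U^2q^{1/2}\cL\bigr)\ll q^2/U_0 .
$$
Expanding $\kappa$, we deduce that $YS_2\ll Y^3qU_0^{-1/2}\lll qY^2$.

To treat $S_1$, we call $(x_1,s_1,x_2,s_2)$ a {\it collision\/} if $f(x_i)\ne0$,
$s_i\in\cS$, and the integers $n_i=x_is_i$ satisfy $n_1-n_2=\ell q$ with
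$\ell\in\Z$. Then $|\ell|\le2^{J+1}Y$. There are $O(1)$ collisions with given
$s_1$, $s_2$ and $b\equiv n_1\pmod q$, and so $O(qY^2)$ in all. We have
\begin{equation}\label{eq:S1}
S_1=\sum_{\text{collisions}}f(x_1)\overline{f(x_2)}
\sum_{h\ne0}w(h)\eq(ah\overline n_1).
\end{equation}

\smallskip\noindent{\it Removing the terms with $h/\ell\in\cC$.}
Fix a nonzero $c=h_0/\ell_0\in\cC$, written in lowest terms. By~\eqref{eq:Fermat},
the terms of~\eqref{eq:S1} with $h=c\ell$ add up to
\begin{equation}\label{eq:line}
\sum_{\substack{\text{collisions}\\ \ell_0\mid\ell,\ \ell\ne0}}
w(c\ell)\,f(x_1)\chi_{ac}(n_1)\,\overline{f(x_2)\chi_{ac}(n_2)} .
\end{equation}
We may include the $O(qY\cL^J)$ collisions with $\ell=0$, with an error
$\lll qY^2$. Let $\eta=\cL^{-C}$. We split the ranges of the $x_i$ into intervals of
length $\eta q$, those of the $s_i$ into intervals of length $\eta Y$, and all four
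ranges into classes modulo $\ell_0$. On each of the resulting $\cL^{O(1)}$ pieces
the condition $\ell_0\mid\ell$ either always holds or always fails, and $w(c\ell)$
is constant up to $O(\eta K^J)$. Replacing it by a constant costs
$O(\eta K^JqY^2\cL^2)$ in total.

On each piece we detect the congruence $n_1\equiv n_2\pmod q$ by the characters
$\chi$ modulo $q$. Every $\chi\chi_{ac}$ is nonprincipal, so by
Lemma~\ref{lem:char} the sums over $s_1$ and $s_2$ are $\lll Y$. By orthogonality
the sums over $x_1$ and $x_2$ have mean square $O(q\cL^2)$ over $\chi$. So each
piece contributes $\lll qY^2$. As $C$ is arbitrary, the sum~\eqref{eq:line} is
$\lll qY^2$.

Since $\#\cC\ll K^{2J}$, we may therefore replace the inner sum in~\eqref{eq:S1} by
$\kappa_\ell(a\overline n_1)$, with an error $\lll qY^2$, where
$$
\kappa_\ell(m)=\sum_{h\in\Z\setminus\ell\cC}w(h)\eq(hm).
$$
We have $|\kappa_\ell(m)|\le\kappa(m)+\#\cC$, and so
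\begin{equation}\label{eq:mass}
\sum_{b\in\F_q^*}\max_\ell|\kappa_\ell(a\overline b)|\ll qK^{2J}.
\end{equation}

\smallskip\noindent{\it Passing to the matrices.}
Given $b$ and $s_2$, there are $O(1)$ values of $n_2$, and
$O(Y\cL/P_1)\lll Y$ values of $s_1$ have a common factor with one of them. So
by~\eqref{eq:mass} and symmetry we may impose the conditions
\begin{equation}\label{eq:coprime}
\gcd(s_1,n_2)=\gcd(s_2,n_1)=1,
\end{equation}
with an error $\lll qY^2$. They imply that $\ell\ne0$. Next, for each collision the
proportion of $D\in\cD$ with $\gcd(D,n_1n_2)>1$ is
$O(K\cL/\min_j\#\cP_j)\lll1$. Using~\eqref{eq:mass} again, we find that
$S_1-S_1'\lll qY^2$, where
$$
S_1'=\frac1{\#\cD}\sum\alpha_{u_1}\beta_{v_1}\overline{\alpha_{u_2}\beta_{v_2}}\,
\kappa_\ell(a\overline n_1).
$$
This sum is over all $u_i$, $v_i$, $s_i$ in their ranges and $D\in\cD$ such that the
integers $n_i=u_iv_is_i$ satisfy $n_1-n_2=\ell q$, $\gcd(D,n_1n_2)=1$
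and~\eqref{eq:coprime}.

To a term of this sum we attach
$$
B=Ds_1,\qquad B'=Ds_2,\qquad
t\equiv\frac{v_2}{Bu_1}\equiv\frac{v_1}{B'u_2}\pmod q .
$$
We have $u_1\nmid v_2$ and $u_2\nmid v_1$, because $0<|\ell|<U$. Hence $B$ and
$B'$ are adjacent elements of $\cB_t$, with
$$
(u_B,v_B)=(u_1,v_2),\qquad(u_{B'},v_{B'})=(u_2,v_1),\qquad\ell(B,B')=\ell .
$$
Conversely, every triple $(t,B,B')$ with $t\in\F_q$, with $B,B'\in\cB_t$ adjacent
and with $v_B,v_{B'}>V$ comes from exactly one term. Furthermore,
$$
\theta_{B'}-\theta_B=\frac{D\ell}{y_By_{B'}}\mand
Dn_1=y_Bv_{B'}\equiv ty_By_{B'}\pmod q .
$$
This gives the key congruence
$$
h\overline n_1\equiv\overline t\cdot\frac h\ell\,(\theta_{B'}-\theta_B)\pmod q,
$$
which shows that $\kappa_\ell(a\overline n_1)=M_t(a\overline t)_{B,B'}$. With
$\psi_B=\alpha_{u_B}\overline{\beta_{v_B}}$ we therefore have
$$
S_1'=\frac1{\#\cD}\sum_{t=0}^{q-1}\Psi(t),\qquad
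\Psi(t)=\sum_{B,B'\in\cB_t}\psi_B\overline{\psi_{B'}}\,M_t(a\overline t)_{B,B'} .
$$

\smallskip\noindent{\it Shifting $t$.}
Let $1\le j\le2X_1X_2$. By~\eqref{eq:UV} we have
$V/U\gg\cL^{-2J}\exp(2\cL^{9/10})$, so $1.1jUZ\le0.1V$. Suppose that
$B\in\cB_{t+j}$ has the pair $(u,v)$ with $v>V$, as is the case when $\psi_B\ne0$.
Then $B\in\cB_t$, with the pair $(u,v-jBu)$. This substitution changes neither the
numbers $\theta_B$ nor the labels. Thus $\Psi(t+j)$ is a value of the Hermitian
form of $M_t(a\overline{(t+j)})$ at a vector with entries bounded by $1$, and
$$
|\Psi(t+j)|\le\#\cB\,\bigl\|M_t\bigl(a\,\overline{(t+j)}\bigr)\bigr\| .
$$
The function $\Psi$ has period $q$. Averaging over $j$ and using~\eqref{eq:BD} and
Lemma~\ref{lem:norm}, we obtain
$$
S_1'\ll\frac Y{K^J}\cdot qY(rK^J)^{1/2}=qY^2(r/K^J)^{1/2}.
$$
Substituting our bounds in~\eqref{eq:T} gives~\eqref{eq:goal}.
\end{proof}

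We also need a linear estimate, which is much simpler.

\begin{lemma}\label{lem:I}
Let $G$ be a basic function, $X<q$ and $|\xi_d|\le1$. Then
$$
\sum_{d\le q^{1/10}}\xi_d\sum_{\substack{x\le X\\d\mid x}}G(x)\lll q .
$$
\end{lemma}

\begin{proof}
Define $f$ on $\F_q$ by $f(x)=\sum_{d\mid x,\ d\le q^{1/10}}\xi_d$ for
$1\le x\le X$ and $f(x)=0$ elsewhere. Let $\mu\ll\cL$ be its mean on $\F_q^*$. Our
sum equals $\sum_m\gamma_m\Phi(a\overline m)$, where
$\Phi(b)=\sum_{s\in\cS}(f(b\overline s)-\mu)$. Since $\sum|f|^2\ll q\cL^3$, we see
from~\eqref{eq:var} that $\sum_{b\ne0}|\Phi(b)|^2\lll qY^2$.

The indicator function of an arithmetic progression in $\F_q$ is a linear
combination of additive characters whose coefficients have absolute sum $O(\cL)$.
For $|\Phi|^2$ this sum is therefore $O(Y^2q^{1/5}\cL^2)$. By the Weil bound for
Kloosterman sums,
$$
\sum_{b\ne0}(\kappa(a\overline b)-1)|\Phi(b)|^2\ll Y^3q^{7/10}\cL^2\lll qY^2 .
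$$
We conclude by~\eqref{eq:Cauchy}.
\end{proof}

\subsection{Sieving}

\begin{lemma}\label{lem:sieve}
Let $1\le C\le J/200$. Suppose that $G$ is a sum of $O(\cL^{J/100-2C})$ basic
functions, all with the same $J$, and that $G\ll1$. Then for $X<q$ we have
\begin{equation}\label{eq:sieve a}
\sum_{p\le X}G(p)=-\sum_{\substack{p_1p_2\le X\\U_1<p_1\le p_2}}G(p_1p_2)
+O(q\cL^{1-C}),
\end{equation}
and for any multiplicative function $f$ with $|f|\le1$ we have
\begin{equation}\label{eq:sieve b}
\sum_{x\le X}f(x)G(x)\ll X\cL^{-1/2}+q\cL^{1-C}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $X\ge q^{1/2}$. Let $\sum'$ denote a sum over the integers
$x\le X$ with a prime factor in $(U_0,U_1]$. We first show that
\begin{equation}\label{eq:dash}
{\sum}'f(x)G(x)\ll q\cL^{1-C}.
\end{equation}
Put $\eta=\cL^{-C}$ and split $(U_0,U_1]$ into $O(\cL/\eta)$ intervals $(U,U']$
with $U'\le(1+\eta)U$. For each of them consider the sum of $f(u)f(v)G(uv)$ over
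primes $u\in(U,U']$ and integers $v\le X/U'$ with no prime factor in $(U_0,U']$. By
Lemma~\ref{lem:II} it is $O(q\cL^{-2C})$. These sums count each $x$
in~\eqref{eq:dash} at most once, and with the correct weight. An integer which they
miss either exceeds $X/(1+\eta)$, or is divisible by a product $uu'$ of primes with
$U_0<u\le u'\le(1+\eta)u$. There are $O(\eta q\cL)$ such integers, which
proves~\eqref{eq:dash}.

By the upper bound sieve, $O(X\cL^{-1/2})$ integers $x\le X$ have no prime factor
in $(U_0,U_1]$. This gives~\eqref{eq:sieve b}.

Now let $f$ be the indicator function of the integers with no prime factor up to
$U_0$. The fundamental lemma~\cite[Lemma~6.3]{IK} supplies weights $|\xi_d|\le1$,
supported on $d\le q^{1/10}$, such that
$$
\sum_{x\le X}\Bigl|f(x)-\sum_{d\mid x}\xi_d\Bigr|
\ll X\exp(-\cL^{1/2}/10)+q^{1/10}.
$$
So $\sum_{x\le X}f(x)G(x)\lll q$ by Lemma~\ref{lem:I}. We subtract~\eqref{eq:dash}.
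Since $U_1^3>q$, the remaining integers are $1$, the primes above $U_1$, and the
products of two such primes. This gives~\eqref{eq:sieve a}.
\end{proof}

\section{Proofs of Main Results}

\subsection{Proofs of Theorems~\ref{thm:primes} and~\ref{thm:mult}}

Let $C=A+3$ and choose $J$ so large that
$$
J/1000+A+2\le J/100-2C .
$$
Put $\delta=1/(2000J)$, $\eta=\cL^{-A-2}$ and
$$
I_j=\left(2^{\lfloor\cL^{(2j-1)\delta}\rfloor},\,
2^{\lfloor\cL^{2j\delta}\rfloor}\right],\qquad j=1,\ldots,J .
$$
Let $\nu_j(n)$ be the number of distinct prime factors of $n$ in $I_j$. We extract
one prime from each $I_j$ with the weights of Ramar\'e, as in~\cite{MR}, that is,
we put
$$
\gamma_m=\zeta^Jg(m)\prod_{j=1}^J\frac1{1+\nu_j(m)} .
$$

We split each $I_j$ into dyadic intervals $(P_j,2P_j]$. Every choice of
$P_1,\ldots,P_J$ satisfies~\eqref{eq:P}. For each choice we split $(Y,2^JY]$ into
$O(1/\eta)$ intervals $(Y',Y'']$ with $Y''\le(1+\eta)Y'$. This partitions the
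products $p_1\cdots p_J$, $p_j\in I_j$, into $O(\cL^{J/1000+A+2})$ sets $\cS$ as in
Section~\ref{sec:not}. Define
$$
\widetilde g(n)=\sum_{\cS}\ \sum_{\substack{n=ms,\ s\in\cS\\m\le q/Y''}}\gamma_m .
$$
This function is supported on $n<q$. There are at most $\prod_j\nu_j(n)$ terms in
the sum, and $1+\nu_j(m)\ge\nu_j(n)$ in each of them, so $|\widetilde g|\le1$.

Let $\cE$ be the set of $n<q$ which exceed $q/(1+\eta)$, or are divisible by the
square of a prime from some $I_j$, or have $\nu_j(n)=0$ for some $j$. For $n<q$
outside $\cE$ there are exactly $\prod_j\nu_j(n)$ terms. As $g$ is stable, each of
them equals $g(n)/\prod_j\nu_j(n)$, so $\widetilde g(n)=g(n)$.

Let $\cA$ be the set of primes, or of positive integers, up to $X$. The first two
conditions defining $\cE$ hold for $O(\eta q)$ integers. To the third we apply
Lemma~\ref{lem:upper}, with $\prod_{p\in I_j}(1-1/p)\ll\cL^{-\delta}$. Hence
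\begin{equation}\label{eq:E}
\#\{x\in\cA:\ x^*\in\cE\}\ll\cL^{-\delta}\#\cA\mand\#\cE\ll q\cL^{-\delta},
\end{equation}
the second bound being the case of all integers up to $q-1$.

The function
$$
G(x)=\widetilde g(x^*)-\frac1{q-1}\sum_{n<q}\widetilde g(n)
$$
is bounded and is a sum of $O(\cL^{J/100-2C})$ basic functions. So
Lemma~\ref{lem:sieve} applies, and $q\cL^{1-C}\le X\cL^{-2}$. Now
Theorem~\ref{thm:mult} follows from~\eqref{eq:sieve b} and~\eqref{eq:E}. The number
of terms in the sum on the right of~\eqref{eq:sieve a} is
$$
\ll\frac X\cL\sum_{U_1<p_1\le q^{1/2}}\frac1{p_1}\ll X\cL^{-11/10},
$$
so Theorem~\ref{thm:primes} follows from~\eqref{eq:sieve a} and~\eqref{eq:E}.

\subsection{Proof of Theorem~\ref{thm:exact}}

Let $J=k-1$ and let $P_1,\ldots,P_J$ be powers of $2$ satisfying~\eqref{eq:P}. Let
$\cS$ consist of all products $p_1\cdots p_J$ with $p_j\in\cP_j$. Put
$M=q/(2^JY)$ and
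$$
\cN=\{ms:\ s\in\cS,\ m\in(M/2,M]\text{ prime}\}.
$$
Each $n\in\cN$ is less than $q$, has $\Omega(n)=k$, and determines $m$, $s$ and the
$P_j$. By the prime number theorem,
\begin{equation}\label{eq:N}
\#\cN\gg\frac{M\#\cS}{\cL}\gg\frac q{\cL\log P_1\cdots\log P_J}
\ge q\cL^{-1-J/1000}.
\end{equation}

The function $G(x)=\mathbf 1_{x^*\in\cN}-\#\cN/(q-1)$ is basic and bounded.
By~\eqref{eq:sieve a} with $C=J/200$,
$$
\#\{p<q:\ p^*\in\cN\}\ge\frac{\pi(q-1)}{q-1}\#\cN
-\#\{x\in\cA_0:\ x^*\in\cN\}+O(q\cL^{1-J/200}).
$$
Since $J>750$, we see from~\eqref{eq:N} that the last term is $o(\#\cN/\cL)$. For
each $s\in\cS$ we apply Lemma~\ref{lem:upper} with $b=a\overline s$ and with $\cQ$
the set of all primes up to $q^{1/100}$. Recalling~\eqref{eq:A0}, we get
$$
\#\{x\in\cA_0:\ x^*\in\cN\}\ll\#\cS\left(\frac{M\#\cA_0}{q\cL}+q^{0.97}\right)
\ll\cL^{-11/10}\#\cN .
$$
Therefore
$$
\#\{p<q:\ p^*\in\cN\}\gg\frac q{\cL^2\log P_1\cdots\log P_J}.
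$$
Over the powers $P$ of $2$ in the range allowed by~\eqref{eq:P} we have
$\sum1/\log P\gg\log\cL$ and $\sum1/(\log P)^2\ll1$. Summing over all
$P_1<\cdots<P_J$ thus gives $\gg q\cL^{-2}(\log\cL)^{J}$ solutions.

\section{Additional Results}\label{sec:add}

For the problem of~\cite{HS}, Lemma~\ref{lem:II} reaches the endpoint
$k\vartheta=2$ with an arbitrary power of $\log q$ to spare.

\begin{theorem}\label{thm:products}
Let $k\ge4$ and $A>0$ be fixed. For a sufficiently large prime $q$, every reduced
residue class modulo $q$ contains a product of $k$ positive integers not exceeding
$q^{2/k}(\log q)^{-A}$.
\end{theorem}

\begin{proof}
Put $N=q^{1/k}\cL^{-A/2}$ and $P_j=2^j\exp((\log\cL)^2)$, and let $\cS$ consist of
all products $p_1\cdots p_J$ with $p_j\in\cP_j$. We apply Lemma~\ref{lem:II} with
$U=N/1.1$ and $\alpha_u=1$. For $\beta$ we take the indicator function of the
products of $k-1$ primes from $(N/2,N]$. For $\gamma$ we take that of the products
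of $k-1$ such primes and one prime up to $N/(2^JY)$. The term $1/(q-1)$
in~\eqref{eq:G} gives a main term
$$
\gg N^{2k}q^{-1}\cL^{-2k-1}=q\cL^{-kA-2k-1},
$$
which dominates the error if $J$ is large enough. So $uvms\equiv a\pmod q$ has a
solution. Joining $s$ to the last prime factor of $m$, we write $uvms$ as a product
of $2k$ integers up to $N$, and we multiply these in pairs.
\end{proof}

Next we show that the characters $\chi_b$ are a real obstruction, so that
Theorem~\ref{thm:mult} does not hold for all multiplicative $g$.

\begin{theorem}\label{thm:Fermat}
For $1\le a<q$ and a sufficiently large prime $q$ we have
$$
\sum_{n<q}\chi_a(n)=o(q)\mand\Bigl|\sum_{x<q}\chi_a(x)\chi_a(x^*)\Bigr|\gg q .
$$
\end{theorem}

\begin{proof}
The first estimate follows from the Burgess bound modulo $q^2$,
see~\cite[Theorem~12.6]{IK}. Write $xx^*=a+\ell q$. By~\eqref{eq:Fermat},
$$
\chi_a(x)\chi_a(x^*)=\chi_a(a)\eq(\ell)
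=\chi_a(a)\exp(2\pi ixx^*/q^2)+O(1/q).
$$
By the Weil bound the points $(x/q,x^*/q)$ are asymptotically equidistributed in the
unit square. So the second sum is $\chi_a(a)(I+o(1))q$, where
$$
I=\int_0^1\!\!\int_0^1e^{2\pi iyz}\,dy\,dz,\qquad
\operatorname{Re}I=\int_0^1\frac{\sin2\pi z}{2\pi z}\,dz>0 .
$$
This proves the second estimate.
\end{proof}

\section{Comments}

We have not proved the conjecture of~\cite{EOS}. All our saving comes from the
factor $K^J$ in~\eqref{eq:BD}, and so from the small prime factors of $x^*$. The
argument therefore says nothing when $x^*$ is prime. The number $800$ in
Theorem~\ref{thm:exact} has not been optimised.

Nor have we obtained a fixed $\vartheta<2/k$ in Theorem~\ref{thm:products}. By our
method this would require $K^J$ to be a power of $q$, while the proof needs
$Z^r=q^{o(1)}$.

Any fixed zero-free half-plane could replace Lemma~\ref{lem:QRH}. Some input about
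zeros is to be expected: if $\lambda(n)$ agreed with the quadratic character $\chi$
modulo $q$ for most $n<q$, then $\lambda(x)\lambda(x^*)$ would usually equal
$\chi(a)$.

Finally, we have used that $q$ is prime, in particular to invert the labels and to
count zeros of rational functions in Lemmas~\ref{lem:Holder} and~\ref{lem:exc}. It
would be interesting to treat composite moduli.

\end{document}
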